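# Sound Attenuation and Superdiffusive Invariance Principle for two-dimensional Compressible Fluctuating Hydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary fluctuating hydrodynamics of a compressible, heat-conducting fluid in dimension $d=2$, with quadratic currents, a fixed ultraviolet cut-off and arbitrary fixed coupling. We prove that the sound, shear and heat modes of wave vector $k$ are damped at rates asymptotic to constants times $|k|^2\sqrt{\log(1/|k|)}$. The constants solve an explicit algebraic system and do not depend on the bare viscosity. After the linear acoustic flow is removed, the modes converge in path space to independent Ornstein–Uhlenbeck processes. All estimates are uniform in the volume. The proof combines an approximate fluctuation–dissipation relation, obtained by cutting the slow modes out of an implicit corrector, with a maximum principle for the resulting damping matrices.

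## 1 Introduction

Linearised hydrodynamics describes the equilibrium fluctuations of a simple fluid by four families of modes: two sound waves, a shear mode and a heat mode. Each is damped at a rate proportional to $|k|^2$. Whether this picture survives the interaction between the modes depends on the dimension.

In dimension $d\ge3$ it is expected to survive, and this is a theorem for some stochastic lattice gases [BEM03]. In dimension $d=1$, nonlinear fluctuating hydrodynamics predicts anomalous power laws [Spo14].

The dimension $d=2$ is critical. Since the discovery of long-time tails [AW70], the transport coefficients of a planar fluid have been expected to diverge. Self-consistent mode-coupling and renormalisation group arguments give the rate $\sqrt{\log}$ [WAG71, PR75, FNS77]; see also [And80, Kov12]. For a lattice gas conserving mass and momentum, [LRY05] proved a $\log\log$ lower bound and argued for the exponent $1/2$. This leaves open how sound is damped in two dimensions, and what replaces the linear fluctuation theory. We answer both questions for the equations of nonlinear fluctuating hydrodynamics.

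### 1.1 The model

Let $\phi=(\varpi,m,h)\in\mathbb R\times\mathbb R^2\times\mathbb R$ be the pressure, momentum and heat fluctuations, normalised to have unit static covariance. Consider
$$\partial_t\phi+\nabla\cdot J(\phi)=\nu\Delta\phi+\sqrt{2\nu}\,\nabla\cdot\dot W,\tag{1.1}$$
where $\dot W$ is a space-time white noise and $J$ is an isotropic Euler current expanded to second order:
$$J_\varpi=cm+(\lambda_1\varpi+\lambda_2h)m,\qquad J_h=(g_1\varpi+g_2h)m,$$
$$J_m=\Big(c\varpi+\tfrac12\big(\kappa_1\varpi^2+2\kappa_2\varpi h+\kappa_3h^2+\kappa_4|m|^2\big)\Big)\mathrm{Id}+g\,m\otimes m .$$
We write $J^j(\phi)=\mathsf A^j\phi+\frac12H^j(\phi,\phi)$ for $j=1,2$, with $H^j$ symmetric and bilinear.

**Assumption 1.1.** We have $c,\nu>0$ and $g,g_1,g_2\neq0$.

For example, the monatomic ideal gas at unit density and temperature has $c=\sqrt2$, $g=g_1=g_2=\lambda_1=\lambda_2=1$, $\kappa_4=-1$ and $\kappa_1=\kappa_2=\kappa_3=0$.

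We work on the torus of side $2\pi N$ and keep the wave vectors in $\Lambda_N=\{k\in N^{-1}\mathbb Z^2:0<|k|\le1\}$. The Fourier coefficients solve
$$d\hat\phi(k)=\big[-(\nu|k|^2+ik_j\mathsf A^j)\hat\phi(k)+\mathcal N_k\big]dt+\sqrt{2\nu}\,|k|\,dW_k,\tag{1.2}$$
$$x\cdot\mathcal N_k=-\frac{i}{4\pi N}\sum_{p+q=k}\mathcal T\big(k,x;\,p,\hat\phi(p);\,q,\hat\phi(q)\big)\qquad(x\in\mathbb R^4).$$
The $W_k$ are standard Brownian motions in $\mathbb C^4$, independent apart from $W_{-k}=\overline{W_k}$. With $\mathcal T_0(k,x;y,z)=x\cdot k_jH^j(y,z)$, we set
$$\mathcal T(k,x;p,y;q,z)=\mathcal T_0(k,x;y,z)-\frac{|k|^2\,\mathcal D}{|k|^2+|p|^2+|q|^2},\tag{1.3}$$
where $\mathcal D=\mathcal T_0(k,x;y,z)-\mathcal T_0(p,y;z,x)-\mathcal T_0(q,z;x,y)$.

If $x\cdot H^j(y,z)$ is totally symmetric, that is if $\lambda_1=\kappa_1$, $\lambda_2=g_1=\kappa_2$, $g_2=\kappa_3$ and $\kappa_4=g$, then $\mathcal D=0$ and (1.2) is the Galerkin truncation of (1.1). For other currents, the quadratic expansion does not conserve $\int|\phi|^2$, and the last term of (1.3) restores this conservation in each triad. That term is $O(|k|^2/|p|)$, so it leaves the leading action of short waves on long waves unchanged.

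In all cases the nonlinearity conserves $\sum|\hat\phi(k)|^2$. It also preserves volume, since $\mathcal N_k$ does not involve $\hat\phi(k)$. Hence (1.2) is globally well posed and the standard Gaussian measure $\mathbb P$ is invariant. We always consider the stationary process, and write $P_t$ for its semigroup.

With $\hat k=k/|k|$, the eigenvectors of $k_j\mathsf A^j$ are
$$e_\pm(k)=\tfrac1{\sqrt2}(1,\pm\hat k,0),\qquad e_\perp(k)=(0,\hat k^\perp,0),\qquad e_h(k)=(0,0,1).$$
A *mode* is a pair $\mu=(k,a)$ with $a\in\{+,-,\perp,h\}$. Its amplitude is $X_\mu=e_a(k)\cdot\hat\phi(k)$. Its frequency is $\omega_\mu=s_ac|k|$, where $s_\pm=\pm1$ and $s_\perp=s_h=0$. The complex conjugate of $X_\mu$ is, up to a sign, the amplitude of a mode of opposite frequency, which we call the conjugate mode.

### 1.2 Main results: sharp damping rates and superdiffusive invariance principle

Let $d_+=d_-=d_{\rm s}$, $d_\perp$ and $d_h$ be positive numbers solving
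$$\begin{aligned}
8\pi\, d_\perp&=\frac{g^2}{d_\perp}+\frac{g^2}{2\sqrt2\,d_{\rm s}},\qquad\qquad 2\pi\, d_h=\frac{g_2^2}{d_\perp+d_h}+\frac{g_1^2}{2\sqrt2\,d_{\rm s}},\\
32\sqrt2\,\pi\, d_{\rm s}&=\frac{4\lambda_1^2+2(g+\kappa_1+\kappa_4)^2+g^2}{d_{\rm s}}+\frac{4(g+\kappa_4)^2+2g^2}{d_\perp}+\frac{4\kappa_3^2}{d_h}+\frac{8\lambda_2^2}{d_\perp+d_h}.
\end{aligned}\tag{1.4}$$
A solution exists. Indeed, the first two equations determine $d_\perp$ and $d_h$ as continuous functions of $d_{\rm s}$, bounded away from $0$ as $d_{\rm s}\to\infty$. The right side of the third then diverges as $d_{\rm s}\to0$ and stays bounded as $d_{\rm s}\to\infty$. Our proof applies to any positive solution, so the next theorem also gives uniqueness.

**Theorem 1.2 (Sharp damping rates).** For every $a$, uniformly in $N$ and $t\ge0$,
$$\Big\|P_tX_{k,a}-\exp\Big(-i\omega_{k,a}t-d_a|k|^2\sqrt{\log(1/|k|)}\;t\Big)X_{k,a}\Big\|_{L^2(\mathbb P)}\longrightarrow0\qquad\text{as }k\to0 .$$

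In particular, the same exponential approximates the correlation $\mathbf E[X_{k,a}(t)\overline{X_{k,a}(0)}]$. In this sense the Brillouin and Rayleigh lines remain Lorentzian. For the ideal gas above, $(d_{\rm s},d_\perp,d_h)\approx(0.274,\,0.227,\,0.443)$.

Our second result identifies the limiting process. Let $\varepsilon\to0$, let $N=N(\varepsilon)$, and set $\tau=\varepsilon^{-2}/\sqrt{\log(1/\varepsilon)}$.

**Theorem 1.3 (Superdiffusive invariance principle).** Let $\mu_j=(k_j,a_j)$, $1\le j\le n$, be modes with $a_j$ fixed and $|k_j|/\varepsilon\to r_j\in(0,\infty)$. Assume that no two are equal or conjugate. Then the processes
$$Y_j^\varepsilon(t)=e^{i\omega_{\mu_j}\tau t}X_{\mu_j}(\tau t)$$
converge jointly in law in $C(\mathbb R_+,\mathbb C^n)$ to independent stationary solutions of
$$dY_j=-d_{a_j}r_j^2\,Y_j\,dt+r_j\sqrt{2d_{a_j}}\;dW_j ,$$
where the $W_j$ are standard complex Brownian motions.

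This covers the lowest modes of the torus ($N=1/\varepsilon$) as well as arbitrarily larger volumes.

**Remark 1.4.** The system (1.4) involves neither $\nu$ nor $c$, but propagation leaves a trace in it. Two shear or heat waves of wave number $|p|$ contribute to the damping of a shear or heat mode $k$ down to $|p|\approx|k|$. When a sound wave takes part, the interaction is detuned by a frequency of order $c|k|$, and it contributes only down to $|p|\approx|k|^{1/2}$. Halving the logarithmic range produces the factors $\sqrt2$ in (1.4). A mode-coupling computation with a single infrared cut-off would miss them.

**Remark 1.5.** The dissipation in (1.1) is a scalar Laplacian acting on all fields. We do not treat degenerate dissipation, non-stationary data, or the derivation of (1.2) from a particle system.

### 1.3 Main novelties

For the two-dimensional stochastic Burgers equation, [CMT25] constructs an explicit approximate resolvent. Two obstacles prevent a similar construction here.

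- *Isotropy.* The self-consistent equation for the damping is homogeneous of degree $-1$. Its iteration is therefore not a contraction, and errors made at microscopic scales are not damped.
- *Sound.* The acoustic flow does not commute with the nonlinearity. The effective damping is complex, it is matrix-valued on the shear–heat plane, and it has no evident regularity in $k$.

We instead define the damping of each mode implicitly, by a finite-dimensional resolvent. The first novelty is a cut-off which removes all slow modes from this resolvent while almost commuting with the generator. The resulting corrector can be used in the presence of other slow modes. This yields an approximate closed equation for the damping matrices. The second novelty is a maximum principle for that equation, which requires neither small coupling nor continuity in $k$.

### 1.4 Relation with the literature

Resolvent methods for superdiffusivity go back to [LQSY04, Yau04]. They give the exponent $1/2$ for the anisotropic KPZ equation, in the Laplace sense and up to $\log\log$ factors [CET23]. The incompressible stochastic Navier–Stokes equation was studied at weak coupling in [CK21].

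At fixed coupling, Gaussian superdiffusive limits are known for a passive particle [ABK24] and for driven systems with one conserved field [CMT25, CKM26, Mou26]. The extension to the Navier–Stokes equation is raised as a question in [CMT25]. We know of no earlier rigorous damping rate or fluctuation limit for sound in a two-dimensional nonlinear fluid model. For a recent physical analysis of a related model with sound, see [Hiu24].

We borrow three ideas. Isolating the transitions that create the two largest wave vectors is from [CMT25]. Commuting the generator with a slowly varying function of the chaos degree is from [LY97]. Deducing convergence of the semigroup from a corrector follows [Mou26].

### Organisation of the paper

Section 2 describes the generator and gives the basic estimates. Section 3 constructs the corrector of a single mode. Section 4 determines the asymptotics of the damping matrices. Section 5 proves the two theorems.

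### Notations

We set $\ell_k=\log(1/|k|)$. Implicit constants depend on the coefficients of (1.1), but never on $N$ or on wave vectors. We write $O(\ell^{-\infty})$ for a quantity that decays faster than every power of $\ell$. Scalar products are antilinear in the first argument, and $\|\cdot\|$ is the $L^2(\mathbb P)$ norm. Since (1.4) is homogeneous, we may rescale time and assume $\nu=1$.

## 2 Preliminaries

### 2.1 The generator

The $X_\mu$ form an orthonormal basis of the first Wiener chaos. Let $\diamond$ be the Wick product, $a_\mu^*=X_\mu\diamond\,\cdot\,$, and $a_\mu$ its adjoint. A *state* is a finite family of modes, with repetitions allowed. The Wick monomials indexed by states form an orthogonal basis of $L^2(\mathbb P)$. Degree always means chaos degree.

On polynomials, the generator is $L=S-i\Omega+A_++A_-$, where
$$S=-\sum_\mu|k|^2a_\mu^*a_\mu,\quad \Omega=\sum_\mu\omega_\mu a_\mu^*a_\mu,\quad A_+=\frac12\sum\mathsf v_\mu^{\mu'\mu''}a^*_{\mu'}a^*_{\mu''}a_\mu,\quad A_-=-A_+^* .$$
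For $\mu=(k,a)$, $\mu'=(p,b)$ and $\mu''=(q,b')$, the coefficient is
$$\mathsf v_\mu^{\mu'\mu''}=-\frac{i\,\mathbf 1_{p+q=k}}{2\pi N}\,\mathcal T\big(k,e_a(k);p,e_b(p);q,e_{b'}(q)\big),\qquad|\mathsf v_\mu^{\mu'\mu''}|\lesssim\frac{|k|}N.\tag{2.1}$$
Indeed, the nonlinear part of $L$ is skew-symmetric and can only change the degree by $+1$, $-1$ or $-3$. Its raising part is $A_+$, and skew-symmetry determines the rest. All these operators preserve the total wave vector.

On a state with wave vectors $k_1,\dots,k_n$, the operator $-S$ is multiplication by $|\mathbf k|^2=\sum|k_i|^2$. We set $\|F\|_{\pm1}=\|(-S)^{\pm1/2}F\|$ and
$$\mathcal M_\omega=-L-i\omega,\qquad\text{so that}\qquad\mathcal M_\omega+\mathcal M_\omega^*=-2S .$$
The operators $S$, $\Omega$ and $A_+$ are derivations for $\diamond$. Hence
$$\mathcal M_{\omega+\omega'}(F\diamond G)=\mathcal M_\omega F\diamond G+F\diamond\mathcal M_{\omega'}G-\mathcal C(F,G),\tag{2.2}$$
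where $\mathcal C(F,G)=-\sum\overline{\mathsf v_\mu^{\mu'\mu''}}\,a_\mu^*(a_{\mu'}F\diamond a_{\mu''}G)$. The same identity holds for $\mathcal M^*$ with the opposite sign in front of $\mathcal C$.

### 2.2 Basic estimates

The operator $A_+$ is a sum over *transitions*, in which one wave vector $k_i$ of a state is replaced by $p,q$ with $p+q=k_i$. If $\chi$ is a function of the wave vectors of a transition, let $A_+[\chi]$ be $A_+$ with the factor $\chi$ inserted.

**Lemma 2.1.** If $F$ is homogeneous of degree $n$, then $\|A_+[\chi]F\|_{-1}^2\lesssim n\,\Theta\,\|F\|_1^2$, where
$$\Theta=\sup\ \sum_i\frac{|k_i|^2}{|\mathbf k|^2}\ \frac1{N^2}\sum_{p+q=k_i}\frac{|\chi|^2}{|p|^2+|q|^2},$$
the supremum being over the states in the support of $F$. The factor $n$ can be omitted if $\chi$ vanishes unless $p,q$ are strictly longer than all other wave vectors of the new state.

*Proof.* Let $f$ be the symmetric kernel of $F$, so that $\|F\|^2=n!\sum|f|^2$. The kernel of $A_+[\chi]F$ is $(n+1)^{-1}\sum_{i<j}f_{ij}$, where $f_{ij}$ is the term creating the variables $i$ and $j$. Put $w_{ij}=|k_i|^2+|k_j|^2$, so that $\sum_{i<j}w_{ij}=n|\mathbf k|^2$ in the new state. By the Cauchy–Schwarz inequality,
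$$|\mathbf k|^{-2}\Big|\sum_{i<j}f_{ij}\Big|^2\le n\sum_{i<j}\frac{|f_{ij}|^2}{w_{ij}} .$$
Summing, and using symmetry and (2.1), gives the claim. In the special case at most one $f_{ij}$ is nonzero, so the last display holds without $n$. ∎

We use this lemma together with the counting bound
$$\frac1{N^2}\sum_{p+q=k,\ |p|\wedge|q|\le R}\frac1{|p|^2+|q|^2}\lesssim\log\Big(1+\frac{R^2}{|k|^2}\Big).\tag{2.3}$$
In particular, $\|A_+X_{k,a}\|_{-1}\lesssim|k|\sqrt{1+\ell_k}$.

**Lemma 2.2.** Let $F$ and $F_j$ be centred polynomials of degree at most $n$.

(i) Let $G_j$ have degree at most $n'$ and a definite total wave vector, each value of which occurs for boundedly many $j$. Then
$$\Big\|\sum_jF_j\diamond G_j\Big\|_{-1}^2\lesssim_{n'}n^{n'}\sum_j\|F_j\|_{-1}^2\|G_j\|^2 .$$
If the $G_j$ are centred, the same holds with $\|F_j\|^2\|G_j\|_{-1}^2$ on the right.

(ii) If no mode occurs in both $F$ and $G$, then $\|F\diamond G\|_{-1}\le\|F\|_{-1}\|G\|$ and $\|F\diamond G\|_1^2=\|F\|_1^2\|G\|^2+\|F\|^2\|G\|_1^2$.

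(iii) $\|\mathcal C(F,X_\mu)\|_{-1}\lesssim\sqrt n\,N^{-1}\|F\|$.

*Proof.* For (i), the tensor products of the kernels have supports of bounded overlap. Symmetrisation is a contraction, and the factorials cost at most a constant times $n^{n'}$. The weight $|\mathbf k|^{-2}$ decreases when variables are added.

For (ii), the norms of Wick monomials in disjoint sets of modes multiply.

For (iii), (2.1) gives $|\langle G,\mathcal C(F,X_{\mu''})\rangle|\lesssim N^{-1}\sum|k|\,\|a_\mu G\|\,\|a_{\mu'}F\|$, where $\mu$ and $\mu'$ determine each other up to four choices. The sum is $\lesssim\|G\|_1\sqrt n\,\|F\|$. ∎

Finally, we recall the Itô trick [GJ13, KLO12]. If $R$ is a centred polynomial and $\theta$ is deterministic with $|\theta|\le1$, then
$$\mathbf E\sup_{t\le T}\Big|\int_0^t\theta(s)R(\phi_s)\,ds\Big|^{2j}\lesssim\big(T\|R\|_{-1}^2\big)^j\tag{2.4}$$
for $j=1$, and also for $j=2$ if $R$ has degree at most two. To see this, write $R=-SF$. Then $2R(\phi_s)ds$ is the sum of the forward and backward martingale differentials of $F$. Apply the Burkholder inequality, and Gaussian hypercontractivity when $j=2$.

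### 2.3 Roadmap

A *block* is a pair $\alpha=(k,s)$ with $s\in\{-1,0,1\}$. Let $E_\alpha$ be the span of the $X_{k,a}$ with $s_a=s$. It has dimension one for sound ($s=\pm1$) and two otherwise. We write $\omega_\alpha=sc|k|$ and $\mathcal M_\alpha=\mathcal M_{\omega_\alpha}$.

In Section 3 we construct an operator $\Gamma_\alpha$ on $E_\alpha$ and a small corrector $y$ such that $\mathcal M_\alpha(\xi+y\xi)\approx\Gamma_\alpha\xi$. In Section 4 we test the equation defining $\Gamma_\alpha$ against corrected pairs of shorter waves. This expresses $\Gamma_\alpha$ through the operators $\Gamma_\beta$ of these waves, and forces it to approach
$$\Upsilon_\alpha=\mathrm{diag}\big(d_a|k|^2\sqrt{\ell_k}\big)_{s_a=s}.$$

## 3 The fluctuation–dissipation relation for one block

Fix $\alpha=(k,s)$ with $\ell=\ell_k\ge\ell_0$, where $\ell_0$ is a large constant. Set
$$w=\ell^{2/5},\qquad n_*=\lceil\ell^{3/5}\rceil,\qquad B=e^{(\log\ell)^2}.$$
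Let $\mathcal H$ be the span of the states with total wave vector $k$ and degree between $2$ and $n_*$, and let $\Pi$ be the orthogonal projection onto it. A state is *fast* if all its wave vectors are longer than $e^{w/3}|k|$.

In Section 3.1 we define a multiplication operator $0\le\Phi\le1$ on $\mathcal H$. Since $\Pi\mathcal M_\alpha\Pi$ has positive real part on the finite-dimensional space $\mathcal H$, we can then set
$$Q=\Phi A_+|_{E_\alpha},\qquad V=(\Pi\mathcal M_\alpha\Pi)^{-1}Q,\qquad\Gamma_\alpha=|k|^2+Q^*V.\tag{3.1}$$
We write $\mathcal E_\alpha(\xi)=\operatorname{Re}\langle\xi,\Gamma_\alpha\xi\rangle$. Then
$$\mathcal E_\alpha(\xi)=|k|^2\|\xi\|^2+\|V\xi\|_1^2,\qquad\|\Gamma_\alpha\xi\|^2\lesssim\ell|k|^2\,\mathcal E_\alpha(\xi),\tag{3.2}$$
because $\|Q\xi\|_{-1}\lesssim\sqrt\ell\,|k|\,\|\xi\|$. In particular $\mathcal E_\alpha(\xi)\lesssim\ell|k|^2\|\xi\|^2$.

**Proposition 3.1.** There are linear maps $y=u+u'$, $\mathsf b$, $\mathsf r$, $\mathsf z$, and their counterparts $y^\dagger=u^\dagger+u'^\dagger$, $\mathsf r^\dagger$, $\mathsf z^\dagger$, from $E_\alpha$ to centred polynomials of total wave vector $k$ and degree at most $n_*$, such that
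$$\begin{aligned}\mathcal M_\alpha(\xi+y\xi)&=\Gamma_\alpha\xi-\mathsf b\xi+\mathsf r\xi+\mathsf z\xi,\\ \mathcal M_\alpha^*(\xi+y^\dagger\xi)&=\Gamma_\alpha^*\xi+\mathsf b\xi+\mathsf r^\dagger\xi+\mathsf z^\dagger\xi.\end{aligned}\tag{3.3}$$
The following properties hold, with or without daggers.

(a) $u\xi$ and $\mathsf r\xi$ are supported on fast states. The degrees of $u\xi$ lie in $[2,n_*-1]$, while $u'\xi$ has degree one and $\mathsf b\xi$ has degree two.

(b) $\|u\xi\|_1\le\|V\xi\|_1$ and $\|u\xi\|+\|u'\xi\|=O(\ell^{-\infty})\|\xi\|$.

(c) $\|\mathsf b\xi\|_{-1}^2\lesssim w|k|^2\|\xi\|^2$, $\ \|\mathsf r\xi\|_{-1}^2\lesssim\ell^{-1/10}\mathcal E_\alpha(\xi)$, and $\|\mathsf z\xi\|_{-1}=O(\ell^{-\infty})|k|\,\|\xi\|$.

The same error $\mathsf b$ appears with opposite signs in the two lines of (3.3). This cancellation is used in Section 4.

### 3.1 The cut-off

Consider a transition $k_i\to(p,q)$ from a state of degree at least two, whose longest wave vector has length $P$. We call it

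- *sharp* if $|k_i|\ge P/B$ and $|p|\wedge|q|\ge B^2P$;
- *flat* if $|k_i|\ge P/B$ and $|k_i|/B\le|p|\wedge|q|<B^2P$;
- *rare* otherwise.

**Lemma 3.2.** Let $F\in\mathcal H$ and $|\chi|\le1$. If $\chi$ is supported on sharp, flat or rare transitions, then $\|A_+[\chi]F\|_{-1}/\|F\|_1$ is respectively
$$O(\sqrt\ell),\qquad O(\sqrt{n_*\log B}),\qquad O(\ell^{-\infty}).$$

*Proof.* Note that $P\ge|k|/n_*$, and apply Lemma 2.1 with (2.3). In the sharp case $\Theta\lesssim\ell$, and the factor $n$ is absent. In the flat case $|p|\wedge|q|\le B^3|k_i|$, so $\Theta\lesssim\log B$. Rare transitions with $|k_i|<P/B$ give $\Theta\lesssim n_*\ell B^{-2}$, and the others give $\Theta\lesssim B^{-2}$. ∎

A cut-off in the shortest wave vector would not commute well enough with the sharp transitions. We therefore use a related quantity which they preserve. At the level of wave vectors, a sharp transition can be undone in at most one way, by merging the two longest. Undo sharp transitions as long as possible, and call the result the *root* of the state. Let $\mathfrak s$ and $\mathfrak r$ be the lengths of the shortest wave vectors of the state and of its root.

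**Lemma 3.3.** We have $\mathfrak r\le\mathfrak s\le B\mathfrak r$. Sharp transitions preserve $\mathfrak r$, and flat transitions change it by a factor of at most $B^2$.

*Proof.* Suppose that the state is not its own root. Let $P$ be the longest length in the root, and let $k_i$ be the first vector to be split. All vectors created from then on have length at least $B^2P$. The other vectors of the root are therefore never split, and there is at least one of them. So $\mathfrak s$ is the shortest of their lengths. Either it equals $\mathfrak r$, or $\mathfrak r=|k_i|$ and $\mathfrak r\le\mathfrak s\le P\le B\mathfrak r$.

Sharp transitions preserve the root by definition. A flat transition creates vectors of length at least $\mathfrak s/B$. If it removes the shortest vector, it leaves another of length at most $P\le B\mathfrak s$. Thus it changes $\mathfrak s$ by a factor of at most $B$, and the claim for $\mathfrak r$ follows. ∎

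Let $\chi_0$ be $0$ on $(-\infty,\frac12]$, $1$ on $[1,\infty)$ and linear in between. On a state of degree $n$, define
$$\Phi=\frac{n_*-n}{n_*-2}\ \chi_0\Big(\frac{\log(\mathfrak r/|k|)}{w}\Big).$$

**Lemma 3.4.** For $F\in\mathcal H$, the commutator $[\Pi(A_++A_-)\Pi,\Phi]F$ is a sum $F_1+F_2$ of terms linear in $F$. Here $F_1$ is supported on fast states, $\|F_1\|_{-1}\lesssim\ell^{-1/20}\|F\|_1$ and $\|F_2\|_{-1}=O(\ell^{-\infty})\|F\|_1$.

*Proof.* The commutator with $A_+$ is $\Pi A_+[\chi]\Pi$, where $\chi$ is the decrement of $\Phi$ along the transition. The commutator with $A_-$ is its adjoint, and so has the same norm from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. Let $F_2$ be the contribution of the rare transitions.

By Lemma 3.3, $|\chi|\lesssim1/n_*$ on sharp transitions and $|\chi|\lesssim(\log B)/w$ on flat ones. By Lemma 3.2, their contribution is at most a constant times
$$\Big(\frac{\sqrt\ell}{n_*}+\frac{\sqrt{n_*}\,(\log B)^{3/2}}{w}\Big)\|F\|_1\lesssim\ell^{-1/10}(\log\ell)^3\|F\|_1 .$$
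If $\chi\ne0$ on such a transition, both of its states have $\mathfrak s\ge\mathfrak r\ge B^{-2}e^{w/2}|k|$, so they are fast. ∎

### 3.2 Proof of Proposition 3.1

Set $u=\Phi V$ and $\mathsf b=(1-\Phi^2)A_+|_{E_\alpha}$. On states of degree two, $\Phi=1$ as soon as $|p|\wedge|q|\ge e^w|k|$. The bound on $\mathsf b$ thus follows from (2.3). The function $u\xi$ is supported on fast states, so
$$\|u\xi\|\le e^{-w/3}|k|^{-1}\|V\xi\|_1=O(\ell^{-\infty})\|\xi\| .$$

We have $\mathcal M_\alpha\xi=|k|^2\xi-A_+\xi$. Since $\Phi$ vanishes in degree $n_*$, the part of $\mathcal M_\alpha u\xi$ of degree at least two is $\Pi\mathcal M_\alpha\Phi V\xi$. The operator $\Phi$ commutes with $S$ and $\Omega$. By Lemma 3.4, this part therefore equals $\Phi^2A_+\xi$ plus two errors, with the properties claimed for $\mathsf r\xi$ and $\mathsf z\xi$.

The part of degree one is $A_+^*\Phi V\xi$. Its projection on $E_\alpha$ is $Q^*V\xi$. Call the remainder $\xi'$. It has norm $O(\ell|k|^2\|\xi\|)$, and it lies in the other blocks with wave vector $k$, where $|\Omega-\omega_\alpha|\ge c|k|$. Define $u'\xi$ by $i(\Omega-\omega_\alpha)u'\xi=-\xi'$. Then $\|u'\xi\|\lesssim\ell|k|\,\|\xi\|$ and
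$$\mathcal M_\alpha u'\xi=-\xi'+(|k|^2-A_+)u'\xi .$$
The last term has $\|\cdot\|_{-1}$ norm $O(\ell^{3/2}|k|^2\|\xi\|)$, and we add it to $\mathsf z\xi$. This proves the first line of (3.3).

For the second line, set $V^\dagger=(\Pi\mathcal M_\alpha^*\Pi)^{-1}Q$ and $u^\dagger=-\Phi V^\dagger$. Then $Q^*V^\dagger=(Q^*V)^*$, and so $\|V^\dagger\xi\|_1=\|V\xi\|_1$. Since $\mathcal M_\alpha^*\xi=|k|^2\xi+A_+\xi$, the same computation applies, with the opposite sign in front of $\mathsf b$. ∎

## 4 The asymptotics of the damping matrices

Set $\zeta_\alpha=\Upsilon_\alpha^{-1/2}\Gamma_\alpha\Upsilon_\alpha^{-1/2}$. The purpose of this section is to prove the following.

**Theorem 4.1.** As $k\to0$, we have $\zeta_\alpha\to\mathrm{Id}$, uniformly in $N$.

For a matrix $\zeta$ with positive definite real part, let $\mathcal K(\zeta)$ be the smallest $K$ such that
$$\|\zeta\eta\|^2+\|\eta\|^2\le K\operatorname{Re}\langle\eta,\zeta\eta\rangle\qquad\text{for all }\eta.\tag{4.1}$$
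Then $\mathcal K\ge2$, $\|\zeta^{\pm1}\|\le\mathcal K$ and $\|\zeta-\mathrm{Id}\|^2\le\mathcal K(\mathcal K-2)$. For scalars, $\mathcal K(\zeta)=(|\zeta|^2+1)/\operatorname{Re}\zeta$ is twice the hyperbolic cosine of the hyperbolic distance from $\zeta$ to $1$. It is strictly convex and invariant under $\zeta\mapsto1/\zeta$.

We write $\mathcal K_\alpha=\mathcal K(\zeta_\alpha)$. By (3.2), $\mathcal K_\alpha\lesssim\sqrt{\ell_k}$. We must show that $\mathcal K_\alpha\to2$.

### 4.1 Resonant pairs

Fix $\alpha=(k,s)$ with $w=\ell^{2/5}\ge\ell_0$, and set $\delta=\ell^{-1/50}$. An unordered pair of blocks $\mathfrak p=\{\beta,\gamma\}$ is *good* if
$$\beta=(p,t),\qquad\gamma=(q,-t),\qquad p+q=k,\qquad w\le\ell_p,\ell_q\le\sigma\ell-w,$$
where $\sigma=1$ if $s=t=0$, and $\sigma=\frac12$ otherwise. It is a *sound pair* if $t\neq0$. Each block belongs to at most one good pair. The detuning $\Omega_{\mathfrak p}=\omega_\beta+\omega_\gamma-\omega_\alpha$ vanishes if $\sigma=1$ and is $O(|k|)$ otherwise. In both cases $|\Omega_{\mathfrak p}|\lesssim e^{-2w}|p|^2$.

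On $E_{\mathfrak p}=E_\beta\diamond E_\gamma\simeq E_\beta\otimes E_\gamma$, define
$$\Gamma_{\mathfrak p}=\Gamma_\beta\otimes1+1\otimes\Gamma_\gamma+i\Omega_{\mathfrak p},\qquad\Upsilon_{\mathfrak p}=\Upsilon_\beta\otimes1+1\otimes\Upsilon_\gamma .$$
Let $\zeta_{\mathfrak p}=\Upsilon_{\mathfrak p}^{-1/2}\Gamma_{\mathfrak p}\Upsilon_{\mathfrak p}^{-1/2}$ and $\mathcal K_{\mathfrak p}=\mathcal K(\zeta_{\mathfrak p})$. Then
$$\mathcal K_{\mathfrak p}\le(1+\delta)\max(\mathcal K_\beta,\mathcal K_\gamma).\tag{4.2}$$
Without the detuning, this follows by adding the two inequalities (4.1) and using
$$\|(Y+Y')^{-1/2}(x+x')\|^2\le\|Y^{-1/2}x\|^2+\|Y'^{-1/2}x'\|^2$$
for positive matrices $Y,Y'$. Adding to $\zeta$ a skew-adjoint matrix of norm $\varrho$ multiplies $\mathcal K$ by at most $(1+\varrho)^2$.

Let $\mathbf E_{\rm g}=\bigoplus E_{\mathfrak p}$, the sum being over good pairs. Let $\boldsymbol\Gamma,\boldsymbol\Upsilon,\boldsymbol\zeta,\mathbf K$ be the direct sums of $\Gamma_{\mathfrak p},\Upsilon_{\mathfrak p},\zeta_{\mathfrak p},\mathcal K_{\mathfrak p}\mathrm{Id}$. Let $Q_{\rm g}$ be $Q$ followed by the projection onto $\mathbf E_{\rm g}$, where $\Phi=1$. Finally, set
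$$G=\boldsymbol\Upsilon^{-1/2}Q_{\rm g}\Upsilon_\alpha^{-1/2},$$
and let $G_{\rm s}$ be the part of $G$ with values in the sound pairs.

**Lemma 4.2.** We have $G^*G=\mathrm{Id}+O(\delta)$ and $G_{\rm s}^*G_{\rm s}\ge c_0\mathrm{Id}$ for a constant $c_0>0$.

*Proof.* Let $\theta$ be the angle from $k$ to $p$. For $s_b=s_{b'}$, set $\mathsf H_a^{bb'}(\theta)=\mathcal T_0(\hat k,e_a(k);e_b(p),e_{b'}(p))$, which is symmetric in $b,b'$. For $s,t=\pm1$, the nonzero values are
$$\mathsf H_\perp^{\perp\perp}=-g\sin2\theta,\qquad\mathsf H_\perp^{tt}=\tfrac g2\sin2\theta,\qquad\mathsf H_h^{h\perp}=-g_2\sin\theta,\qquad\mathsf H_h^{tt}=tg_1\cos\theta,$$
$$\sqrt2\,\mathsf H_s^{\perp\perp}=s(g+\kappa_4-g\cos2\theta),\qquad\sqrt2\,\mathsf H_s^{hh}=s\kappa_3,\qquad\sqrt2\,\mathsf H_s^{h\perp}=-\lambda_2\sin\theta,$$
$$\sqrt2\,\mathsf H_s^{tt}=t\lambda_1\cos\theta+\tfrac s2(g+\kappa_1+\kappa_4+g\cos2\theta).$$
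On a good pair, $q=-p+O(e^{-w}|p|)$. So the entries of $Q_{\rm g}$ are $|k|(2\pi N)^{-1}(\mathsf H_a^{bb'}+O(e^{-w}))$, up to phases that do not depend on $a$.

Since $N|p|\ge e^w$, sums over $p$ can be replaced by integrals. Each pair is counted twice in such a sum. Using $\int_w^{\sigma\ell-w}x^{-1/2}dx=2\sqrt{\sigma\ell}+O(\sqrt w)$, we obtain
$$(G^*G)_{aa'}=\frac1{2\pi\sqrt{d_ad_{a'}}}\sum_{s_b=s_{b'}}\sqrt\sigma\ \frac{\langle\mathsf H_a^{bb'}\mathsf H_{a'}^{bb'}\rangle_\theta}{d_b+d_{b'}}+O\big(\sqrt{w/\ell}\big),$$
where $\langle\cdot\rangle_\theta$ is the angular mean. By the values above, the main term vanishes for $a\ne a'$. The condition that it equal $1$ for $a=a'$ is exactly (1.4). The sound pairs alone contribute a diagonal matrix, which is positive because $g,g_1\ne0$. ∎

The other pairs contribute little.

**Lemma 4.3.** For $\xi,\xi'\in E_\alpha$,
$$|\langle(Q-Q_{\rm g})\xi',V\xi\rangle|\lesssim\sqrt w\,|k|\,\|\xi'\|\,\mathcal E_\alpha(\xi)^{1/2}.$$

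*Proof.* Call a state of degree two *oscillating* if $|\Omega-\omega_\alpha|\ge B|\mathbf k|^2$. Split $(Q-Q_{\rm g})\xi'=F_{\rm osc}+F_{\rm rest}$ accordingly.

Define $F$ by $-i(\Omega-\omega_\alpha)F=F_{\rm osc}$. Then $\|F\|_1\le B^{-1}\|F_{\rm osc}\|_{-1}\lesssim B^{-1}\sqrt\ell\,|k|\,\|\xi'\|$. By (3.1),
$$\langle F_{\rm osc},V\xi\rangle=\langle F,Q\xi\rangle-\langle(A_+-S)F,V\xi\rangle .$$
By Lemma 3.2 and (3.2), this is $O(\ell^{-\infty})|k|\,\|\xi'\|\,\mathcal E_\alpha(\xi)^{1/2}$.

It remains to show that the sum of $N^{-2}(|p|^2+|q|^2)^{-1}$ over the states that are neither good nor oscillating is $O(w)$. The states with $\ell_p\le2w$, $\ell_p\ge\ell-2w$ or $|\ell_p-\ell/2|\le2w$ contribute $O(w)$. Consider any other state, with blocks $(p,t)$ and $(q,t')$.

If $t+t'\ne0$, then $|\Omega-\omega_\alpha|\ge c|p|/2$, and the state is oscillating.

If $t+t'=0$ and the pair is not good, then $(s,t)\ne(0,0)$ and $|p|\le e^{-2w}|k|^{1/2}$. In this case
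$$\Omega-\omega_\alpha=c|k|\big(t\cos\theta-s+O(e^{-2w})\big).$$
So the state is oscillating unless $\theta$ lies in at most two arcs of length $O(e^{-w})$. These arcs contain a proportion $O(e^{-w})$ of the lattice points of each dyadic shell, and contribute $O(\ell e^{-w})$ in total. ∎

### 4.2 The closed equation

The next proposition says that $\zeta_\alpha\approx G^*\boldsymbol\zeta^{-1}G$, in a form that requires no a priori bound on $\mathbf K$.

**Proposition 4.4.** Let $\eta\in E_\alpha$ and $\mathcal E=\operatorname{Re}\langle\eta,\zeta_\alpha\eta\rangle$. There is $x\in\mathbf E_{\rm g}$ such that
$$\|\zeta_\alpha\eta-G^*x\|\lesssim\delta\sqrt{\mathcal E},\qquad\|\mathbf K^{-1/2}(G\eta-\boldsymbol\zeta x)\|\lesssim\delta\sqrt{\mathcal E},\qquad\operatorname{Re}\langle x,\boldsymbol\zeta x\rangle\le(1+C\delta)\mathcal E.\tag{4.3}$$

*Proof.* Let $\xi=\Upsilon_\alpha^{-1/2}\eta$ and $\mathcal V=V\xi$, so that $\mathcal E=\mathcal E_\alpha(\xi)\ge\|\mathcal V\|_1^2$. Let $\mathcal V_{\rm g}$ be the projection of $\mathcal V$ onto $\mathbf E_{\rm g}$, and set $x=\boldsymbol\Upsilon^{1/2}\mathcal V_{\rm g}$. The first bound follows from (3.1) and Lemma 4.3, since $\sqrt w\,\ell^{-1/4}\le\delta$.

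*Step 1. Test functions.* Each map $\mathsf m$ of Proposition 3.1 extends linearly to $\mathbf E_{\rm g}$ by
$$\mathsf m(\xi_1\diamond\xi_2)=\mathsf m_\beta\xi_1\diamond\xi_2+\xi_1\diamond\mathsf m_\gamma\xi_2\qquad(\xi_1\in E_\beta,\ \xi_2\in E_\gamma).$$
For $\psi\in\mathbf E_{\rm g}$, put $U\psi=\psi+y\psi$ and $U^\dagger\psi=\psi+y^\dagger\psi$. Both belong to $\mathcal H$. Put also $[\psi]^2=\operatorname{Re}\langle\psi,\boldsymbol\Gamma\psi\rangle$, so that $[\psi]^2\ge\sum|p|^2\|\psi_{\mathfrak p}\|^2$. We claim that, up to terms of degree one,
$$\mathcal M_\alpha U\psi=\boldsymbol\Gamma\psi-\mathsf b\psi+R\psi,\qquad\mathcal M_\alpha^*U^\dagger\psi=\boldsymbol\Gamma^*\psi+\mathsf b\psi+R^\dagger\psi,\tag{4.4}$$
with
$$\|R\psi\|_{-1}+\|R^\dagger\psi\|_{-1}\lesssim\delta[\psi],\qquad\|\mathsf b\psi\|_{-1}\lesssim\delta\|\boldsymbol\Upsilon^{1/2}\psi\|,\qquad\|U\psi\|_1\le(1+C\delta)[\psi].\tag{4.5}$$

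We treat $U$, the case of $U^\dagger$ being identical. Since $\ell_p\ge w$, we have $\ell_p^{-1/10}\le\delta^2$, and every $O(\ell_p^{-\infty})$ is $O(\ell^{-\infty})$. Expand the uncorrected factor in the basis of modes $X_\mu$. By (2.2) and (3.3), $R\psi$ consists of $\mathsf r\psi$, $\mathsf z\psi$, and sums of terms of the forms
$$y_\beta\xi_1\diamond(\mathcal M_\gamma+i\Omega_{\mathfrak p})X_\mu\qquad\text{and}\qquad\mathcal C(y_\beta\xi_1,X_\mu),$$
where $X_\mu\in E_\gamma$, together with the same terms with $\beta$ and $\gamma$ exchanged. We bound these in turn.

- In every state of $\mathsf r_\beta\xi_1\diamond X_\mu$, the mode $\mu$ is the only one with the shortest wave vector. So these terms are orthogonal for distinct $\mu$. Lemma 2.2(ii) and Proposition 3.1(c) give $\|\mathsf r\psi\|_{-1}\lesssim\delta[\psi]$.
- We have $\|(\mathcal M_\gamma+i\Omega_{\mathfrak p})X_\mu\|_{-1}\lesssim\sqrt\ell\,|q|$. By Lemma 2.2(i), the terms of the first form and $\mathsf z\psi$ contribute $O(\ell^{-\infty})[\psi]$.
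- By Lemma 2.2(iii), the terms of the second form contribute at most
$$O(\ell^{-\infty})\sum_{\mathfrak p}\frac{\|\psi_{\mathfrak p}\|}N\le O(\ell^{-\infty})\Big(\sum_{\mathfrak p}\frac1{N^2|p|^2}\Big)^{1/2}[\psi]=O(\ell^{-\infty})[\psi].$$

Next, Lemma 2.2(i) in bounded degree gives $\|\mathsf b\psi\|_{-1}^2\lesssim\sum\ell_p^{2/5}|p|^2\|\psi_{\mathfrak p}\|^2$, which is the second bound in (4.5).

For the third bound, $\psi$ and the terms of $u\psi$ are mutually orthogonal, as in the first item. Lemma 2.2(ii), Proposition 3.1(b) and (3.2) give $\|\psi+u\psi\|_1^2\le(1+\delta)[\psi]^2$. Finally, $u'$ preserves wave vectors, so $\|u'\psi\|_1=O(\ell^{-\infty})[\psi]$. This proves the claim.

*Step 2. Testing.* We have $\Pi\mathcal M_\alpha\mathcal V=Q\xi$. The right side has degree two and satisfies $\|Q\xi\|_{-1}\lesssim\sqrt{\ell\mathcal E}$. Hence both $\langle U\psi,\mathcal M_\alpha\mathcal V\rangle$ and $\langle U^\dagger\psi,\mathcal M_\alpha\mathcal V\rangle$ equal $\langle\psi,Q_{\rm g}\xi\rangle+O(\delta[\psi]\sqrt{\mathcal E})$. The second identity in (4.4) then gives
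$$\langle\psi,Q_{\rm g}\xi\rangle=\langle\psi,\boldsymbol\Gamma\mathcal V_{\rm g}\rangle+\langle\mathsf b\psi,\mathcal V\rangle+O(\delta[\psi]\sqrt{\mathcal E}).\tag{4.6}$$
Both $[\psi]$ and $\|\boldsymbol\Upsilon^{1/2}\psi\|$ are at most $\|\mathbf K^{1/2}\boldsymbol\Upsilon^{1/2}\psi\|$. So (4.5) and (4.6) yield the second bound in (4.3) by duality.

Now use $\mathcal M_\alpha+\mathcal M_\alpha^*=-2S$, the first identity in (4.4), and (4.6). The terms containing $\mathsf b$ cancel, and
$$2\langle U\psi,-S\mathcal V\rangle=\langle U\psi,\mathcal M_\alpha\mathcal V\rangle+\langle\mathcal M_\alpha U\psi,\mathcal V\rangle=\langle\psi,(\boldsymbol\Gamma+\boldsymbol\Gamma^*)\mathcal V_{\rm g}\rangle+O(\delta[\psi]\sqrt{\mathcal E}).$$
Take $\psi=\mathcal V_{\rm g}$. The last bound in (4.5) gives $[\mathcal V_{\rm g}]\le(1+C\delta)\sqrt{\mathcal E}$, which is the third bound in (4.3). ∎

Applying (4.1) on each pair, and then the last two bounds of (4.3), we find
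$$\|\mathbf K^{-1/2}x\|^2+\|\mathbf K^{-1/2}G\eta\|^2\le(1+C\delta)\mathcal E.\tag{4.7}$$
Apply $G^*\mathbf K^{1/2}$ to the two vectors on the left. The first bound of (4.3) and Lemma 4.2 then give the *maximum principle*
$$\mathcal K_\alpha\le(1+C\delta)\,\|G^*\mathbf KG\|.\tag{4.8}$$

### 4.3 Proof of Theorem 4.1

*Step 1. Boundedness.* Let $M(\ell)<\infty$ be the supremum of $\mathcal K_\alpha$ over all $N$ and all blocks with $\ell_0\le\ell_k\le\ell$. If $\ell/2<\ell_k\le\ell$, all sound pairs of $\alpha$ have $\ell_p,\ell_q\le\ell/2$. For large $\ell$, (4.2), (4.8) and Lemma 4.2 give
$$\mathcal K_\alpha\le(1+C\ell^{-1/50})M(\ell)-c_0\big(M(\ell)-M(\ell/2)\big).$$
Hence $M(\ell)\le(1+C'\ell^{-1/50})M(\ell/2)$, and $M$ is bounded.

Let $\bar K$ be the limit superior of $\mathcal K_\alpha$ as $k\to0$, taken over all $N$. Let $\bar K_{\rm s}$ be the same quantity for sound blocks only. The same inequalities give $\bar K\le\bar K-c_0(\bar K-\bar K_{\rm s})$, so $\bar K_{\rm s}=\bar K$.

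*Step 2. The case of equality.* Call a sequence of sound blocks $\alpha$ *extremal with limit $\zeta_*$* if $k\to0$, $\zeta_\alpha\to\zeta_*$ and $\mathcal K(\zeta_*)=\bar K$. Such a sequence exists by Step 1. For a block $\beta$ in a sound pair $\mathfrak p$ of $\alpha$, let $\mathsf w_\alpha(\beta)$ be the squared norm of the component of $G$ in $E_{\mathfrak p}$. We claim that
$$\sum_\beta\mathsf w_\alpha(\beta)\,|\zeta_\beta-1/\zeta_*|^2\longrightarrow0.\tag{4.9}$$

Take a unit vector $\eta$ in Proposition 4.4. Then $\|G\eta\|\to1$ and $\langle G\eta,x\rangle\to\zeta_*$. Since $\mathbf K\le\bar K+o(1)$, (4.7) gives
$$\|x\|^2+1\le\bar K\operatorname{Re}\zeta_*+o(1)=|\zeta_*|^2+1+o(1).$$
Therefore $\|x-\zeta_*G\eta\|\to0$. By the second bound of (4.3), $\|(1-\zeta_*\boldsymbol\zeta)G\eta\|\to0$.

On a sound pair, $\zeta_{\mathfrak p}=\frac12(\zeta_\beta+\zeta_\gamma)+o(1)$. Moreover, $\zeta_\beta$ and $\zeta_\gamma$ lie within $o(1)$ of the disc $\{\mathcal K\le\bar K\}$, and $1/\zeta_*$ is an extreme point of that disc. So if $\zeta_{\mathfrak p}$ is close to $1/\zeta_*$, then so are $\zeta_\beta$ and $\zeta_\gamma$. This proves (4.9).

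*Step 3. Conclusion.* By the proof of Lemma 4.2, for $\beta=(p,t)$ in a sound pair of $\alpha=(k,s)$,
$$\mathsf w_\alpha(\beta)\gtrsim\frac{\mathsf H_s^{tt}(\theta)^2-O(e^{-w})}{N^2|p|^2\,\ell_k}.\tag{4.10}$$
Here $\mathsf H_s^{tt}$ is a nonzero trigonometric polynomial, because $g\neq0$. So the blocks with $\ell_k/4\le\ell_p\le\ell_k/3$ have weight bounded below. By (4.9), we can choose among them blocks $\alpha'$ with $\zeta_{\alpha'}\to1/\zeta_*$. This new sequence is also extremal, so (4.9) gives
$$\sum_\beta\mathsf w_{\alpha'}(\beta)\,|\zeta_\beta-\zeta_*|^2\longrightarrow0 .$$

The sound blocks with $\ell_k/20\le\ell_p\le\ell_k/10$ belong to good pairs of both $\alpha$ and $\alpha'$. By (4.10), the sum of $\min(\mathsf w_\alpha,\mathsf w_{\alpha'})$ over these blocks is bounded below. Indeed, the minimum of the squares of two nonzero trigonometric polynomials has positive mean, uniformly over their relative rotation.

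Hence $\zeta_*=1/\zeta_*$. Since $\operatorname{Re}\zeta_*>0$, we get $\zeta_*=1$ and $\bar K=2$. ∎

## 5 The superdiffusive invariance principle

We use the setting of Theorem 1.3, and now write $\ell=\log(1/\varepsilon)$.

### 5.1 Convergence of the semigroup

Let $F=X_1\diamond\dots\diamond X_{n'}$ be a fixed Wick monomial in the amplitudes $X_{\mu_j}$ and their conjugates. Let $\omega$ be its total frequency. Let $\gamma$ be the sum over its factors of $d_a|k|^2\sqrt{\ell_k}$, so that $\tau\gamma$ converges. Let $F^{(j)}$ be $F$ without its $j$-th factor, and set
$$\tilde F=F+\sum_jyX_j\diamond F^{(j)} .$$

**Lemma 5.1.** We have $\|\tilde F-F\|=O(\ell^{-\infty})$ and $\mathcal M_\omega\tilde F=\gamma F+R+R'$, where $\tau\|R\|_{-1}^2\to0$ and $\tau\|R'\|\to0$.

*Proof.* The first claim follows from Proposition 3.1(b), since Wick multiplication by $F^{(j)}$ costs only a power of the degree.

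For the second, expand using (2.2) and (3.3). Let $R'=\sum_j(\Gamma-\Upsilon)X_j\diamond F^{(j)}$. Then $\|R'\|=o(\varepsilon^2\sqrt\ell)$ by Theorem 4.1. The remaining terms form $R$, and Lemma 2.2 bounds their squared $\|\cdot\|_{-1}$ norms as follows.

- The terms $\mathsf bX_j\diamond F^{(j)}$ give $O(\ell^{2/5}\varepsilon^2)$.
- The terms $\mathsf rX_j\diamond F^{(j)}$ give $\ell^{-1/10}O(\varepsilon^2\sqrt\ell)$. Here we use part (ii), as fast states share no mode with $F$, and the bound $\mathcal E_\alpha(X_j)\lesssim\varepsilon^2\sqrt\ell$ from Theorem 4.1.
- The term $A_-F$ gives $O(N^{-2})=O(\varepsilon^2)$.
- Every other term contains $\mathsf z$ or $y$, and gives $O(\ell^{-\infty})\varepsilon^2$.

Hence $\tau\|R\|_{-1}^2\lesssim\ell^{-1/10}$. ∎

Apply Itô's formula to $e^{(i\omega+\gamma)t}\tilde F(\phi_t)$. Its drift is $e^{(i\omega+\gamma)t}\big(\gamma(\tilde F-F)-R-R'\big)$. We bound the integral of $R$ by (2.4), and the other two by stationarity. Taking conditional expectations gives, locally uniformly in $t$,
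$$\big\|e^{i\omega\tau t}P_{\tau t}F-e^{-\gamma\tau t}F\big\|\longrightarrow0.\tag{5.1}$$

*Proof of Theorem 1.2.* Apply (5.1) to $F=X_{k,a}$ with $\varepsilon=|k|$, along an arbitrary sequence of $(k,N)$ with $k\to0$. This covers $t\le T\tau$ for every fixed $T$. For $t\ge T\tau$, contractivity gives $\|P_tF\|\le\|P_{T\tau}F\|\le e^{-d_aT}+o(1)$. Let $T\to\infty$. ∎

### 5.2 Convergence of the finite-dimensional laws

For every $t$, the vector $Y^\varepsilon(t)$ is a standard complex Gaussian. Conjugate modes have opposite frequencies, so the Wick monomial $F$ evaluated on $Y^\varepsilon(t)$ equals $e^{i\omega\tau t}F(\phi_{\tau t})$. The limiting Ornstein–Uhlenbeck semigroup $P_t^{\lim}$ multiplies this monomial by $e^{-t\lim\tau\gamma}$. Thus (5.1) and the Markov property give, for $s\le t$,
$$\mathbf E\big[f(Y^\varepsilon(t))\,\big|\,\phi_r,\ r\le\tau s\big]-(P^{\lim}_{t-s}f)(Y^\varepsilon(s))\longrightarrow0\quad\text{in }L^2$$
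for every polynomial $f$. By density and contractivity, the same holds for bounded continuous $f$. Backward induction over the sampling times gives the convergence of the finite-dimensional laws.

### 5.3 Tightness

It suffices to treat one component $Y=Y_j^\varepsilon$ on a bounded time interval. Take $F=X_{\mu_j}$ in Lemma 5.1. Itô's formula and (2.4) give a continuous martingale $M$ such that
$$e^{i\omega\tau t}\tilde F(\phi_{\tau t})=\tilde Y(t)+o(1),\qquad\tilde Y(t)=Y(0)-\tau\gamma\int_0^tY(s)\,ds+M(t).\tag{5.2}$$
The supremum of the error over the interval tends to $0$ in $L^2$.

We first show that $\tilde Y$ is tight. The integral term is clearly tight. For $M$, Doob's inequality gives
$$\mathbf P\Big(\sup_{s\le r}|M(t+s)-M(t)|>2\varrho\Big)\le\varrho^{-1}\,\mathbf E\big(|M(t+r)-M(t)|-\varrho\big)_+ .$$
By (5.2), the increment on the right is at most $|Y(t+r)-Y(t)|+C\int_t^{t+r}|Y|$, up to an error vanishing in $L^2$. The first term is bounded in $L^2$ and converges in law to the modulus of a Gaussian of variance $O(r)$. The second has second moment $O(r^2)$. So the limit superior of the probability is $O_\varrho(r^2)$. Summing over $O(1/r)$ intervals and letting $r\to0$ proves that $M$ is tight.

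It remains to compare $Y$ with $\tilde Y$. Since $\|\tilde F-F\|=O(\ell^{-\infty})$, the maximum of $|Y-\tilde Y|$ over the grid $\ell^{-3}\mathbb N$ tends to $0$ in probability.

Between grid points, we use the equation for $Y$ itself. Its drift is $\tau e^{i\omega\tau t}(A_+F-|k|^2F)$, and $\|A_+F-|k|^2F\|_{-1}^2\lesssim\ell\varepsilon^2$. Its martingale part is a Brownian motion of bounded variance rate. By (2.4) with $j=2$, the oscillation of $Y$ on an interval of length $r$ has fourth moment $O(\ell r^2)$. For $r=\ell^{-3}$, the sum over all grid intervals is $O(\ell^{-2})$.

Therefore $Y-\tilde Y\to0$ uniformly in probability, and $Y$ is tight. Together with Section 5.2, this proves Theorem 1.3. ∎
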